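# Large-data scattering in weighted spaces for the defocusing mass-subcritical NLS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three results for $i\partial_tu+\Delta u=|u|^pu$ on $\mathbb R^d$ with $2/d<p<4/d$. First, at the Strauss exponent in dimensions $d\ge3$, every solution in the scale-critical weighted space is global and scatters. This removes the a priori bound assumed by Killip, Masaki, Murphy and Visan, and proves the asymptotic completeness conjecture for the three-dimensional quadratic equation. Second, in every dimension, large-data scattering in $\Sigma$ holds on an explicit interval of powers below the Strauss exponent. The proof uses a new monotonicity formula based on optimal transport. Third, scattering in $\Sigma$ fails for generic data when $2/d<p<4/(d+2)$.

## 1. Introduction

Consider
$$i\partial_tu+\Delta u=F(u),\qquad F(z)=|z|^pz,\qquad x\in\mathbb R^d,\quad 0<p<4/d, \tag{1.1}$$
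and put
$$s=\frac2p-\frac d2,\qquad \alpha=2-\frac{dp}2=ps,\qquad r=p+2 .$$
The scale-invariant weighted space is $\mathcal F\dot H^s=L^2(|x|^{2s}dx)$. We also use $\Sigma=H^1\cap L^2(|x|^2dx)$. A solution *scatters in $X$* if $e^{-it\Delta}u(t)$ converges in $X$ to limits $u_\pm$ as $t\to\pm\infty$. The Strauss exponent $p_{\rm St}$ is the positive root of $dp^2+(d-2)p=4$.

### Known results

**The critical space.** Let $\max(\frac2d,\frac4{d+2})<p<\frac4d$. Masaki [Ma] proved local well-posedness in the class $e^{-it\Delta}u\in C(I;\mathcal F\dot H^s)$, with data at a finite or infinite time. Killip, Masaki, Murphy and Visan proved the following conditional result.

> **Theorem** [KMMV, Theorem 1.1]. If a maximal-lifespan solution in this class satisfies $\sup_{t\in I_{\max}}\|e^{-it\Delta}u(t)\|_{\mathcal F\dot H^s}<\infty$, then it is global and scatters in $\mathcal F\dot H^s$.

No conservation law controls this norm. Shen and Wu proved large-data scattering for certain stronger, subcritical weights [SW1]. For $(d,p)=(3,1)$ and radial critical data, they proved global existence, without scattering [SW2]. For the same equation, Guo, Shen, Wu and Yang solved the radial final data problem on $(0,\infty)$. They conjectured that the wave operators are defined on all of $\mathcal F\dot H^{1/2}(\mathbb R^3)$ and are onto [GSWY, §1].

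**The space $\Sigma$.** Scattering fails for $p\le2/d$ [Ba]. For $p>2/d$, solutions with data in $\Sigma$ scatter in $L^2$ [TY] and in $H^1$ [BGTV]. Scattering in $\Sigma$ for all data is known for $p>p_{\rm St}$ [Ts] and for $p=p_{\rm St}$ [CW, NO]. Below $p_{\rm St}$, it was known only for restricted data or under an a priori bound [CW, NO, BFGV]. In particular, small data scatter when $p>\max(\frac2d,\frac4{d+2})$. Burq, Georgiev, Tzvetkov and Visciglia asked whether $u_+\in\Sigma$ for all $p>2/d$ [BGTV, §1].

### New results

**Theorem 1.** *Let $d\ge3$ and $p=p_{\rm St}$; for example, $d=3$ and $p=1$. Every maximal-lifespan solution of (1.1) with $e^{-it\Delta}u\in C(I_{\max};\mathcal F\dot H^s)$ is global and scatters in $\mathcal F\dot H^s$. The wave operators $u_\pm\mapsto u(0)$ are everywhere defined bijections of $\mathcal F\dot H^s$.*

There is no assumption of smallness, symmetry or boundedness. The case $d=3$ is the conjecture of [GSWY].

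Let $p_*$ be the positive root of $2dp^2+(3d-2)p=12$. Then $p_*<p_{\rm St}$ in every dimension.

**Theorem 2.** *Let $d\ge1$ and $u(0)\in\Sigma$. If $1/d<p<4/d$, then*
$$\|(x+2it\nabla)u(t)\|_2\lesssim_u t^{\alpha/3}\qquad(t\ge1). \tag{1.2}$$
*If $p_*<p<4/d$, then $u$ scatters in $\Sigma$.*

The pseudoconformal law gives (1.2) with $t^{\alpha/2}$, which is the source of the restriction $p\ge p_{\rm St}$.

**Theorem 3.** *Let $d\ge3$ and $2/d<p<4/(d+2)$. The data $u(0)\in\Sigma$ whose $L^2$ scattering state satisfies $xu_+\notin L^2$ form a dense $G_\delta$ subset of $\Sigma$.*

So the question of [BGTV] has a negative answer. Moreover, the small-data threshold $4/(d+2)$ is sharp even for the defocusing equation.

| $d$ | $\max(\frac2d,\frac4{d+2})$ | $p_*$ | $p_{\rm St}$ |
|---|---|---|---|
| 1 | 2 | 2.212… | 2.561… |
| 2 | 1 | 1.302… | 1.414… |
| 3 | 0.8 | 0.946… | 1 |

We do not settle scattering in $\Sigma$ between the first two exponents in this table, nor Theorem 1 for other $(d,p)$.

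### Methods

For Theorem 1 we use the smoothing operators of the $I$-method [CKSTT]. We average the truncated pseudoconformal energies over the truncation parameter, as in real interpolation. With a suitable time-dependent weight, the average is scale invariant and its dissipation absorbs every commutator error.

For Theorem 2 we regard the density as a particle in Wasserstein space, moving in a displacement convex potential [Mc]. The factor $2/3$ gained in the exponent is the one known for Nesterov's equation with subcritical damping [ACR]. Testing a positive stress tensor against the Hessian of a transport potential follows Serre [Se]. The obstacle is that the quantum stress is not positive. We show that its contribution has the right sign when the target measure is the minimizer in one step of the scheme of [JKO].

For Theorem 3 we show that a periodic array of zeros amplifies the weighted norm by an arbitrarily large factor. We then superpose many rescaled copies.

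Sections 3, 4 and 5 are independent of one another.

## 2. Preliminaries

We use the standard Cauchy theory [Caz]. In particular, (1.1) defines a global flow of homeomorphisms of $\Sigma$. By time reversal it suffices to consider $t>0$.

The pseudoconformal transform $v(\tau,x)=\tau^{-d/2}e^{i|x|^2/4\tau}\,\bar u(1/\tau,x/\tau)$ solves
$$i\partial_\tau v+\Delta v=\tau^{-\alpha}F(v). \tag{2.1}$$
For $t=1/\tau$, the function $e^{-i\tau\Delta}v(\tau)$ is a fixed multiple of $\overline{\mathcal F[e^{-it\Delta}u(t)]}(\cdot/2)$, and
$$\|v(\tau)\|_{\dot H^\sigma}=2^{-\sigma}\||x|^\sigma e^{-it\Delta}u(t)\|_2 .$$
Equation (2.1) is invariant under $v\mapsto\lambda^{s-d/2}v(\tau/\lambda^2,x/\lambda)$.

Set
$$K(v)=2\|\nabla v\|_2^2,\qquad G(v)=\tfrac4r\|v\|_r^r,\qquad E=K+\tau^{-\alpha}G .$$
For $H^1$ solutions, mass is conserved and
$$E'=-\alpha\tau^{-\alpha-1}G,\qquad (\tau^\alpha E)'=\alpha\tau^{\alpha-1}K. \tag{2.2}$$
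Let $g(\rho)=\frac4r\rho^{1+p/2}$ and $P=\frac p2g$. The fields $\rho=|v|^2$, $j=2\operatorname{Im}(\bar v\nabla v)$ and $\Pi=4\operatorname{Re}(\nabla v\otimes\nabla\bar v)$ satisfy, in distributions,
$$\partial_\tau\rho+\operatorname{div}j=0,\qquad \partial_\tau j+\operatorname{div}(\Pi-\nabla^2\rho)+\tau^{-\alpha}\nabla P(\rho)=0. \tag{2.3}$$

When $p\le1$ we have $\big||z|^p-|\zeta|^p\big|\le|\zeta|^{p-1}|z-\zeta|$. Therefore
$$\big|\operatorname{Im}\big[(F(z)-F(\zeta))\overline{(z-\zeta)}\big]\big|\le|\zeta|^p|z-\zeta|^2 .$$
So if $v$ solves (2.1), and $U$ solves it with an error $e$, then
$$\Big|\frac d{d\tau}\|v-U\|_2\Big|\le\tau^{-\alpha}\|U\|_\infty^p\|v-U\|_2+\|e\|_2. \tag{2.4}$$
For a cutoff $0\le\chi\le1$, the same inequality holds for $\chi(v-U)$ with the extra term $2\|\nabla\chi\|_\infty\|\nabla(v-U)\|_2$.

For $\varrho\in[2,\infty]$ with $\varrho>p$, define $m(\varrho)$ by $1/m(\varrho)=1-dp/(2\varrho)$.

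**Lemma 2.1.** *Let $z\in C(I;L^2)$ have locally finite Strichartz norms and satisfy $|(i\partial_\tau+\Delta)z-e|\le V|z|$, with $e\in L^1L^2$. For any $\tau_0\in I$,*
$$\sup_I\|z\|_2\le C\big(\|z(\tau_0)\|_2+\|e\|_{L^1L^2}\big)$$
*in each of the following cases.*

*(a) $V\in L^{m(\varrho)}L^{\varrho/p}$. Here $C$ depends on the norm of $V$, and $e^{-i\tau\Delta}z$ converges in $L^2$ at the ends of $I$.*

*(b) $d\ge3$ and $V=V_1+V_2$, where $\varrho_k<\infty$ and $V_k$ is sufficiently small in $L^{m(\varrho_k),\infty}L^{\varrho_k/p}$.*

*Proof.* Define the admissible pair $(q,\tilde r)$ by $2/q=dp/(2\varrho)$ and $1-2/\tilde r=p/\varrho$. Hölder's inequality gives
$$\|Vz\|_{L^{q'}L^{\tilde r'}}\le\|V\|_{L^{m(\varrho)}L^{\varrho/p}}\|z\|_{L^qL^{\tilde r}}.$$
For (a), subdivide $I$ and apply the Strichartz estimates. For (b), use $L^{m,\infty}\cdot L^{q,2}\subset L^{q',2}$ for each $V_k$. For $2<q<\infty$, the Strichartz estimates remain valid with $L^{q,2}$ and $L^{q',2}$ in time ([NO]; see [KMMV, §2.3]), so both terms can be absorbed. ∎

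## 3. Proof of Theorem 1

In this section $d\ge3$ and $p=p_{\rm St}\le1$. Then
$$s=\frac1{1+p},\qquad\alpha=1-s,\qquad\frac dr=\frac d2-s .$$
In particular, $\dot H^s\subset L^r$. Write $2^*=2d/(d-2)$.

**Proposition 3.1.** *Let $0\le\tau_-<\tau_+\le\infty$. Every solution $v\in C((\tau_-,\tau_+);\dot H^s)$ of (2.1) is bounded in $\dot H^s$.*

Applied to $u(t)$ and to $\bar u(-t)$, this verifies the hypothesis of the theorem of [KMMV] for every maximal solution. So all solutions are global and scatter, including those with data at $t=\pm\infty$. Together with local existence and uniqueness, this gives Theorem 1.

By scaling, we may assume $\tau_-<1<\tau_+$.

### 3.1. A criterion for boundedness

**Lemma 3.2.** *There is $\epsilon_0>0$ such that $v$ is bounded in $\dot H^s$ on any interval on which $v=v_1+v_2$ with*
$$\|v_1\|_r\le\epsilon_0,\qquad\text{and either}\quad\|v_2\|_2\le\epsilon_0\tau^{s/2}\quad\text{or}\quad\|v_2\|_{2^*}\le\epsilon_0\tau^{-\alpha/2}\quad\text{throughout}.$$
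*Near an endpoint $\tau_\pm\in(0,\infty)$, it suffices that $\|v_1\|_r+\|v_2\|_2$ be bounded.*

*Proof.* Let $z_y=v(\cdot+y)-v$. Then $z_y\in C L^2$ and $(i\partial_\tau+\Delta)z_y\in CL^{r'}$, so its Strichartz norms are locally finite. Also
$$|(i\partial_\tau+\Delta)z_y|\lesssim\tau^{-\alpha}(|v|^p+|v(\cdot+y)|^p)|z_y| .$$
For $\varrho=2,r,2^*$, the values of $1/m(\varrho)$ are $\alpha-\frac{ps}2$, $\alpha$ and $\alpha+\frac{p\alpha}2$. Thus Lemma 2.1(b) applies under the first hypothesis. Under the second, it applies on a short interval next to the endpoint. In both cases $\|z_y(\tau)\|_2\lesssim\|z_y(\tau_0)\|_2$ uniformly in $y$. Now use $\|v\|_{\dot H^s}^2\sim\int\|z_y\|_2^2|y|^{-d-2s}dy$. ∎

### 3.2. The interval $[1,\tau_+)$

Here we use almost conservation of mass, as [GSWY] do for radial data. For $T\in[1,\tau_+)$ put
$$U(\tau)=e^{i(\tau-1)\Delta}P_{\le T^{-1/2}}v(1),\qquad\epsilon_T=\|U(1)\|_{\dot H^s},$$
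where $P_{\le M}$ is the projection to frequencies $|\xi|\le M$. The Sobolev and Bernstein inequalities give
$$\|U\|_r\lesssim\epsilon_T,\qquad\|U\|_\infty^p\lesssim\epsilon_T^pT^{-s},\qquad\|F(U)\|_2\le\|U\|_\infty^{p/2}\|U\|_r^{r/2}\lesssim\epsilon_T^{1+p}T^{-s/2}.$$
By the Strichartz estimates, $v-U\in CL^2$. Since $\int_1^T\tau^{-\alpha}d\tau\lesssim T^s$, inequality (2.4) yields
$$\|v(T)-U(T)\|_2\lesssim_v\|P_{>T^{-1/2}}v(1)\|_2+\epsilon_T^{1+p}T^{s/2}.$$
The right side is $O(T^{s/2})$. As $T\to\infty$, it is $o(T^{s/2})$ and $\epsilon_T\to0$. By Lemma 3.2, $v$ is bounded in $\dot H^s$ on $[1,\tau_+)$.

### 3.3. Truncated energies

For $N>0$ let $I_N=(1-N^{-2}\Delta)^{-1/2}$, and put
$$b=I_Nv,\qquad f=I_NF(v)-F(b),\qquad K_N=K(b),\qquad G_N=G(b).$$
The kernel $k_N$ of $I_N$ is a probability density. It satisfies $\int|y|^\beta k_N\lesssim N^{-\beta}$ for $\beta\ge0$, and $\int|y|^p|\nabla k_N|\lesssim N^{1-p}$. For $1<\varrho<\infty$, Mikhlin's theorem gives
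$$\|\nabla I_N\phi\|_\varrho\lesssim N\|\phi\|_\varrho,\qquad\|\phi-I_N\phi\|_\varrho\lesssim N^{-1}\|\nabla I_N\phi\|_\varrho. \tag{3.1}$$
In particular, $b\in CW^{1,r}$. We also have $\nabla b\in CL^2$.

**Lemma 3.3.** *We have*
$$\|\nabla f\|_{r'}\lesssim N^{-p}\|\nabla b\|_r^{1+p},\qquad\|\nabla I_NF(v)\|_{r'}\lesssim\|v\|_r^p\|\nabla b\|_r,$$
$$0\le G(v)-G_N\lesssim N^{-2}\|v\|_r^p\|\nabla b\|_r^2 .$$

*Proof.* Let $w=v-b$, and let $B=DF(b)$ be the real-linear derivative. Since $DF$ is Hölder continuous of order $p$,
$$F(v)=F(b)+Bw+R,\qquad|R|\lesssim|w|^{1+p},\qquad\|B(\cdot-y)-B\|_{r/p}\lesssim|y|^p\|\nabla b\|_r^p .$$
Using $b=I_Nb+I_Nw$, we find
$$\nabla f=[I_N,B]\nabla b+[\nabla I_N,B]w+\nabla I_NR .$$
By the kernel bounds and (3.1), the $L^{r'}$ norms of these three terms are at most constant multiples of
$$N^{-p}\|\nabla b\|_r^{1+p},\qquad N^{1-p}\|\nabla b\|_r^p\|w\|_r,\qquad N\|w\|_r^{1+p}.$$
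As $\|w\|_r\lesssim N^{-1}\|\nabla b\|_r$, the first estimate follows. The second follows from $\nabla I_NF(v)=B\nabla b+\nabla f$ and $N^{-1}\|\nabla b\|_r\lesssim\|v\|_r$.

For the third, write
$$G(v)-G_N=\tfrac4r\iint k_N(y)\big(|v(x-y)|^r-|b(x)|^r\big)\,dy\,dx$$
and expand around $b(x)$. The linear term integrates to zero in $y$. The remainder is nonnegative and at most $C\|v\|_r^p\int k_N(y)\|v(\cdot-y)-b\|_r^2\,dy$. Finally, $\|v(\cdot-y)-b\|_r\lesssim(N^{-1}+|y|)\|\nabla b\|_r$. ∎

The function $b$ solves (2.1) with error $\tau^{-\alpha}f$. Hence
$$\frac d{d\tau}(K_N+\tau^{-\alpha}G_N)=-\alpha\tau^{-\alpha-1}G_N+\mathcal R_N,\qquad\mathcal R_N=4\tau^{-\alpha}\operatorname{Im}\int\big(\nabla f\cdot\nabla\bar b+\tau^{-\alpha}f\,\overline{F(b)}\big). \tag{3.2}$$

To estimate the last term, let $1/\varrho=1/r+1/d$, $\mu=p(1-p)$ and $\nu=(1-p)^2$. Sobolev embedding gives $\|f\|_{\varrho'}\lesssim\|\nabla f\|_{r'}$. The exponents satisfy
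$$2p+\mu+\nu=1+p,\qquad\frac{2p}r+\frac\mu{2^*}+\nu\Big(\frac1r-\frac1d\Big)=\frac1\varrho .$$
So the Hölder and Sobolev inequalities give
$$\|F(b)\|_\varrho\lesssim\|b\|_r^{2p}\|\nabla b\|_2^\mu\|\nabla b\|_r^\nu .$$
Here $\mu=\nu=0$ if $d=3$, and $r<d$ if $d\ge4$. These bounds also justify (3.2) by mollification in $x$. For $\tau\sim1$ we obtain
$$|\mathcal R_N|\lesssim N^{-p}\Big(\|\nabla b\|_r^r+\|v\|_r^{2p}K_N^{\mu/2}\|\nabla b\|_r^{2-\mu}\Big). \tag{3.3}$$

### 3.4. The averaged functional

Parametrize $N$ by $\lambda=N^{-2\alpha}$. Then $K_N$ is a decreasing function of $\lambda$. For $\lambda_0=N_0^{-2\alpha}$, Plancherel's theorem gives
$$\int_0^{\lambda_0}K_N\,d\lambda\sim\int\min\big(\lambda_0|\xi|^2,|\xi|^{2s}\big)|\hat v|^2\,d\xi\gtrsim\|v-I_{N_0}v\|_{\dot H^s}^2. \tag{3.4}$$

We will choose small constants $\kappa$ and then $\varepsilon$, depending only on $d$. After that we choose $\Gamma\ge1$, depending on $v$. Put
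$$\lambda_\tau=\kappa^2\Gamma^{-r}\tau^\alpha,\qquad\omega(\tau,\lambda)=\big(1-\sqrt{\lambda/\lambda_\tau}\big)_+,$$
$$\mathcal H(\tau)=\int_0^\infty\omega\,(K_N+\tau^{-\alpha}G_N)\,d\lambda,\qquad\mathcal D(\tau)=\int_0^{\lambda_\tau}\sqrt{\lambda/\lambda_\tau}\,K_N\,d\lambda .$$
Both functionals are finite, continuous in $\tau$, and invariant under the scaling of (2.1). The key property of the weight is that
$$\int_0^\infty\omega\,\tau^{-\alpha}d\lambda=\tfrac13\kappa^2\Gamma^{-r}\quad\text{does not depend on }\tau. \tag{3.5}$$

**Coercivity.** Suppose $\mathcal H(\tau)\le\varepsilon$. Since $\omega\ge\frac12$ for $\lambda\le\lambda_\tau/4$, monotonicity in $\lambda$ gives $\int_0^{\lambda_\tau}K_N\,d\lambda\le8\varepsilon$. Also $G_N\le8\varepsilon\kappa^{-2}\Gamma^r$ for some $\lambda\le\lambda_\tau/4$. For $\varepsilon$ small, (3.4) therefore implies
$$\|v(\tau)\|_r\le\Gamma,\qquad\text{and}\qquad\lambda K_N\le1,\quad\|v-I_Nv\|_r\le\epsilon_0\quad\text{for all }\lambda\le\lambda_\tau. \tag{3.6}$$

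Let $\delta=c\,\Gamma^{-(1+p)}$, where $c=c(d)$ is small.

**Lemma 3.4.** *Let $J=[\tau',\tau'']$ with $\delta/2\le\log(\tau''/\tau')\le\delta$, and suppose $\mathcal H\le\varepsilon$ on $J$. Then the values of $\mathcal D$ on $J$ are comparable, and*
$$\mathcal H(\tau'')-\mathcal H(\tau')\ge\frac\alpha4\int_J\mathcal D\,\frac{d\tau}\tau .$$

*Proof.* Rescale so that $\tau''=1$. The pair $(q,r)$ with $q=2+2p$ is admissible, and $1-2/q=\alpha$. By Lemma 3.3 and (3.6),
$$\|\nabla I_NF(v)\|_{L^{q'}_JL^{r'}}\lesssim\delta^\alpha\Gamma^p\|\nabla b\|_{L^q_JL^r}=c^\alpha\|\nabla b\|_{L^q_JL^r}.$$
Fix $c$ small, and apply the Strichartz estimates to $\nabla b$ starting from any point of $J$. We find that $K_N(\tau)\sim K_N(1)$ on $J$, uniformly in $N$, and that $\|\nabla b\|_{L^q_JL^r}^2\lesssim K_N(1)$. Since $K_N$ decreases in $\lambda$, it follows that $\mathcal D(\tau)\sim\mathcal D(1)$ on $J$.

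In the estimates below, write $K_N$ for $K_N(1)$. Since $\delta^{-2/q}\sim\Gamma$, Hölder's inequality gives
$$\int_J\|\nabla b\|_r^\beta\,d\tau\lesssim\delta\,(\Gamma K_N)^{\beta/2}\qquad(0<\beta\le q).$$
Insert this in (3.3) and in Lemma 3.3. We use $N^{-p}=\lambda^{(1+p)/2}$ and $2p+1-\mu/2=r(1+p)/2$. For $\lambda\le\lambda_1$,
$$\int_J|\mathcal R_N|\,d\tau\lesssim\delta K_N\Big[(\lambda\Gamma^r)^{1/2}(\lambda K_N)^{p/2}+(\lambda\Gamma^r)^{(1+p)/2}\Big],$$
$$\int_J(G(v)-G_N)\,d\tau\lesssim\delta K_N\,\Gamma^{1+p}\lambda^{1/\alpha}\le\delta K_N\,\lambda\Gamma^r .$$
Now $\lambda\Gamma^r=\kappa^2\lambda/\lambda_1\le1$ and $\lambda K_N\le1$. Hence
$$\int_0^{\lambda_1}\!\!\int_J\big(|\mathcal R_N|+G(v)-G_N\big)\,d\tau\,d\lambda\lesssim\kappa\,\delta\,\mathcal D(1). \tag{3.7}$$

Multiply (3.2) by $\omega$ and integrate. By (3.5), we may subtract $G(v)$ from $G_N$ in the result:
$$\mathcal H(1)-\mathcal H(\tau')=\frac\alpha2\int_J\mathcal D\,\frac{d\tau}\tau+\int_0^{\lambda_1}\!\!\int_J\Big[\partial_\tau(\omega\tau^{-\alpha})\,(G_N-G(v))+\omega\mathcal R_N\Big]d\tau\,d\lambda .$$
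Both $\omega$ and $\partial_\tau(\omega\tau^{-\alpha})$ are bounded by absolute constants. The first term is comparable to $\delta\mathcal D(1)$. By (3.7), the second is at most half of the first in absolute value once $\kappa$ is small. ∎

### 3.5. The interval $(\tau_-,1]$

Fix $\tau_1\in(\tau_-,1)$. The set $v([\tau_1,1])$ is compact in $\dot H^s$. By (3.4), (3.5) and $G_N\le G(v)$, we have $\sup_{[\tau_1,1]}\mathcal H\to0$ as $\Gamma\to\infty$. Choose $\Gamma$ so that this supremum is at most $\varepsilon/2$ and $\delta\le\log(1/\tau_1)$.

Suppose $\tau\le\tau_1$ and $\mathcal H\le\varepsilon$ on $[\tau,1]$. Partition $[\tau,1]$ into intervals as in Lemma 3.4. Then
$$\mathcal H(\tau)+\frac\alpha4\int_\tau^1\mathcal D(\sigma)\,\frac{d\sigma}\sigma\le\mathcal H(1)\le\frac\varepsilon2. \tag{3.8}$$
By continuity, (3.8) holds on all of $(\tau_-,\tau_1]$, and so does (3.6).

If $\tau_->0$, then $\|v\|_r\le\Gamma$ and Lemma 3.2 finish the proof.

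If $\tau_-=0$, then (3.8) and the comparability in Lemma 3.4 give $\mathcal D(\tau)\to0$ as $\tau\to0$. Let $N(\tau)$ correspond to $\lambda=\lambda_\tau$, and put $v_2=I_{N(\tau)}v$. Then
$$\|v_2\|_{2^*}^2\lesssim K_{N(\tau)}\lesssim\mathcal D(\tau)/\lambda_\tau=o(\tau^{-\alpha}),\qquad\|v-v_2\|_r\le\epsilon_0 .$$
So Lemma 3.2 applies near $\tau=0$. This proves Proposition 3.1 and Theorem 1. ∎

## 4. Proof of Theorem 2

Estimate (1.2) is a consequence of the following statement about (2.1).

**Proposition 4.1.** *Let $1/d<p<4/d$, and let $v\in C((0,\infty);H^1)$ solve (2.1). Then*
$$K(\tau)\le C(d,p)\,\tau^{-2\alpha/3}E(1)\qquad(0<\tau\le1).$$

In §§4.1–4.4, integrals are over $\mathbb T=\mathbb R^d/L\mathbb Z^d$ unless stated otherwise.

### 4.1. A transport envelope

For a smooth $\rho>0$ on $\mathbb T$ and $h>0$, define
$$\mathcal M_h(\rho)=\inf_T\Big\{h\int g(T_\#\rho)+\frac12\int|x-T(x)|^2\rho\Big\}.$$
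Here $T$ ranges over diffeomorphisms of $\mathbb R^d$ with $T(x)-x$ periodic, and $T_\#\rho$ is the pushed-forward density.

We use the periodic form of Caffarelli's regularity theorem [CE], combined with Schauder estimates. Suppose that $\varphi$ is convex, that $\varphi-|x|^2/2$ is periodic, and that $\nabla\varphi$ pushes one positive $C^{k,\beta}$ density on $\mathbb T$ to another, with $k\ge0$ and $0<\beta<1$. Then $\varphi\in C^{k+2,\beta}$ and $\nabla^2\varphi>0$.

**Lemma 4.2.** *The infimum is attained at $T=\nabla\varphi$, where $\varphi$ is smooth and $A=\nabla^2\varphi>0$. There is a smooth periodic $q>0$ such that*
$$T^{-1}(y)=y+\nabla q(y),\qquad\nu:=T_\#\rho=(q/2h)^{2/p}. \tag{4.1}$$
*If $\tau\mapsto(h,\rho)\in(0,\infty)\times C^\infty(\mathbb T)$ is $C^2$, then so is $\tau\mapsto\mathcal M_h(\rho)$.*

*Proof.* We use the duality argument of [Ga]. For continuous periodic $q$, let $q^c(x)=\min_y[\frac12|x-y|^2+q(y)]$. Let $g^*(a)=\sup_{n\ge0}(an-g(n))$. Then
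$$\int q^c\rho-h\int g^*(q/h)\le\mathcal M_h(\rho). \tag{4.2}$$
Replace $q$ by the smaller function $\sup_x[q^c(x)-\frac12|x-y|^2]$. This preserves $q^c$ and does not decrease the left side. Functions of this form are uniformly Lipschitz, and $\frac12|y|^2+q$ is convex. The left side tends to $-\infty$ as the mean of such a $q$ tends to $\pm\infty$. So a maximizer $q$ exists.

For almost every $x$, the minimum defining $q^c(x)$ is attained only at $T(x)=\nabla\varphi(x)$, where $\varphi$ is the Legendre transform of $\frac12|y|^2+q$. Taking the first variation in $q$ gives
$$T_\#\rho=(g^*)'(q/h)=(q_+/2h)^{2/p}=:\nu .$$

Let $y_0$ minimize $q$. Then $|x-T(x)|\le|x-y_0|$, so $T$ maps $B(y_0,\epsilon)$ into $B(y_0,2\epsilon)$. Hence $\min\nu=\nu(y_0)\ge2^{-d}\min\rho>0$. Thus $\nu$ is positive and Lipschitz. Iterating the regularity theorem shows that $\varphi$, $q$ and $\nu$ are smooth. The cost of this $T$ equals the left side of (4.2), so $T$ is a minimizer.

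Finally, $q$ solves
$$\log\det(\mathrm{Id}+\nabla^2q)+\log\rho(y+\nabla q)-\tfrac2p\log(q/2h)=0 .$$
The linearization is elliptic, with zeroth-order coefficient $-2/(pq)<0$. It is therefore invertible from $C^{2,\beta}(\mathbb T)$ to $C^{0,\beta}(\mathbb T)$. The implicit function theorem gives a local $C^2$ family of solutions. Each of them gives equality in (4.2), which proves the last claim. ∎

### 4.2. The sign of the quantum pressure

**Lemma 4.3.** *With $A$ as in Lemma 4.2,*
$$\mathcal Q:=-\int\rho\,\nabla^2\log\rho:A\ge0 .$$

*Proof.* Put $V=-\log\rho$ and $W=-\log\nu$, so that $V=W(\nabla\varphi)-\log\det A$. We differentiate this equation twice, as in [Ko]. The cofactor matrix of $A$ is divergence free, so for any smooth $\phi$,
$$\rho^{-1}\operatorname{div}(\rho A^{-1}\nabla\phi)=A^{-1}:\nabla^2\phi-(\nabla W)(T)\cdot\nabla\phi .$$
Consequently
$$V_{ij}=\big(A\,(\nabla^2W)(T)\,A\big)_{ij}-\rho^{-1}\operatorname{div}(\rho A^{-1}\nabla A_{ij})+\operatorname{tr}(A^{-1}\partial_iA\,A^{-1}\partial_jA).$$
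Multiply by $\rho A_{ij}$, sum, and integrate. The second term contributes $\sum\int\rho\,\nabla A_{ij}\cdot A^{-1}\nabla A_{ij}\ge0$. The third term is a Gram matrix, so its contribution is also nonnegative. Regarding $A$ as a function of $y=T(x)$, we obtain
$$\mathcal Q\ge\int\nu\operatorname{tr}(A^3\nabla^2W)\,dy. \tag{4.3}$$

By (4.1), $\nabla^2q=A^{-1}-\mathrm{Id}$ and
$$\tfrac p2\nabla^2W=\frac{\mathrm{Id}-A^{-1}}q+\frac{\nabla q\otimes\nabla q}{q^2}.$$
For $a>0$ we have $a^3(1-a^{-1})\ge1-a^{-1}$. Applying this to the eigenvalues of $A$ gives
$$\tfrac p2\mathcal Q\ge-\int\frac\nu q\,\Delta q=\Big(\frac2p-1\Big)\int\nu\,\frac{|\nabla q|^2}{q^2}.$$
This is nonnegative when $p\le2$, which covers all $d\ge2$.

If $d=1$, write $q=n^2$ with $n>0$. Then $\frac p4W''\ge-n''/n$ and $A^{-1}=1+2n'^2+2nn''$. For either sign of $n''$,
$$-n''A^3\ge-n''(1+2n'^2)^{-3}=-(\Psi(n'))',\qquad\Psi(a):=\int_0^a(1+2\sigma^2)^{-3}d\sigma .$$
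Since $\nu$ is a multiple of $n^{4/p}$ and $p<4$, inequality (4.3) gives, for some $c>0$,
$$\mathcal Q\ge c\Big(\frac4p-1\Big)\int n^{4/p-2}\,n'\,\Psi(n')\ge0 .\qquad∎$$

### 4.3. A virial inequality

We regularize the conservation laws rather than the equation. Assume $v\ne0$ and fix $\tau_1\in(0,1)$. Define
$$\mathcal S\phi=\sum_{k\in L\mathbb Z^d}(e^{\delta\Delta}\phi)(\cdot+k).$$
In §§4.3–4.4, the symbols $\rho,j,\Pi$ denote the images under $\mathcal S$ of the fields in (2.3), and $\pi=\mathcal S[P(|v|^2)]$. The quantities $K$ and $G$ still refer to $v$.

These fields are smooth in $x$ and satisfy (2.3) with $\pi$ in place of $P(\rho)$. The density $\rho$ is positive and $C^2$ in $\tau$, and $j$ is $C^1$ in $\tau$. We have $\int\operatorname{tr}\Pi=2K$ and $\int\pi=\frac p2G$. Since $\nabla\rho+ij=\mathcal S(2\bar v\nabla v)$, the Cauchy–Schwarz inequality gives
$$R:=\Pi-\frac{j\otimes j+\nabla\rho\otimes\nabla\rho}\rho\ge0 .$$
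In terms of the velocity $\mathbf u=j/\rho$, the momentum equation reads
$$\rho(\partial_\tau+\mathbf u\cdot\nabla)\mathbf u=-\operatorname{div}\big(R-\rho\nabla^2\log\rho+\tau^{-\alpha}\pi\,\mathrm{Id}\big). \tag{4.4}$$

Given $\epsilon>0$, we can choose $\delta$ small and then $L$ large so that
$$\sup_{\tau\in[\tau_1,1]}\|\pi-P(\rho)\|_{L^1(\mathbb T)}\le\epsilon. \tag{4.5}$$
Indeed, $|v|^2$ ranges over a compact subset of $L^1\cap L^{1+p/2}(\mathbb R^d)$. So $e^{\delta\Delta}P(|v|^2)-P(e^{\delta\Delta}|v|^2)\to0$ in $L^1(\mathbb R^d)$, uniformly in $\tau$, as $\delta\to0$. For fixed $\delta$, the density $\rho$ is bounded uniformly in $L\ge1$. The error caused by periodization is then bounded by a constant times the mass of $e^{\delta\Delta}|v|^2$ outside $[-L/2,L/2]^d$, which tends to zero uniformly.

By (4.5), $\int g(\rho)=G+O(\epsilon)$. Constants in $O(\epsilon)$ may depend on $\tau_1$, but not on $\delta$ or $L$.

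Fix $\tau_0\in[\tau_1,1]$ and $h>0$. Let $T,A,\nu$ be given by Lemma 4.2 for $\rho(\tau_0)$, and write $G_\nu=\int g(\nu)$. Let $X_\tau$ be the flow of $\mathbf u$ with $X_{\tau_0}=\mathrm{id}$. Put
$$w(\tau)=\frac12\int|X_\tau(x)-T(x)|^2\rho(\tau_0,x)\,dx .$$

**Lemma 4.4.** *At $\tau=\tau_0$,*
$$|w'|\le2\sqrt{Kw},\qquad w''\le2K-\tau^{-\alpha}(G-G_\nu)+O(\epsilon).$$

*Proof.* We have $w'=\int(x-T)\cdot j$ and $\int\rho|\mathbf u|^2\le2K$. This gives the first bound. By (4.4) and integration by parts,
$$\begin{aligned}w''&=\int\rho|\mathbf u|^2+\int(\mathrm{Id}-A):\big(R-\rho\nabla^2\log\rho+\tau^{-\alpha}\pi\,\mathrm{Id}\big)\\&=2K-\int A:R-\mathcal Q-\tau^{-\alpha}\int\pi\,(\operatorname{tr}A-d).\end{aligned}$$
Both $\int A:R$ and $\mathcal Q$ are nonnegative, so it remains to bound the pressure term.

Define $\tilde\rho\in(0,\rho]$ by $P(\tilde\rho)=\min(\pi,P(\rho))$, and let $n=\nu\circ T$. Then
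$$\operatorname{tr}A-d\ge\log\det A=\log(\rho/n)\ge\log(\tilde\rho/n).$$
Since $P=\frac p2g$ and $\log a\ge1-1/a$,
$$P(\tilde\rho)\log\frac{\tilde\rho}n\ge g(\tilde\rho)\Big(1-(n/\tilde\rho)^{p/2}\Big)\ge g(\tilde\rho)-\rho\,\frac{g(n)}n .$$
Now $\int\rho\,g(n)/n=G_\nu$ and $\int g(\tilde\rho)=G+O(\epsilon)$. The remaining part satisfies $\int(\pi-P(\tilde\rho))(\operatorname{tr}A-d)\ge-d\epsilon$, because $\pi\ge P(\tilde\rho)$ and $\operatorname{tr}A>0$. ∎

### 4.4. The monotonicity formula

Let $\eta=\alpha/3\in(0,\frac12)$. Define
$$h(\tau)=\frac{\tau^{2-\alpha}}{\eta(3-5\eta)},\qquad\Phi(\tau)=\tau^{2\eta-1}\mathcal M_{h(\tau)}(\rho(\tau)),$$
$$\mathcal L(\tau)=\tau^{2\eta}E(\tau)-\eta\Big(\Phi'+\frac{2-4\eta}\tau\Phi\Big).$$
By Lemma 4.2, $\Phi$ is $C^2$.

Fix $\tau_0$, and construct $\nu$ and $w$ as above with $h=h(\tau_0)$. The map $T\circ X_\tau^{-1}$ pushes $\rho(\tau)$ to $\nu$. Therefore
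$$\Phi(\tau)\le\bar\Phi(\tau):=\frac{\tau^{1-\eta}}{\eta(3-5\eta)}G_\nu+\tau^{2\eta-1}w(\tau),$$
with equality at $\tau_0$. So $\Phi'=\bar\Phi'$ and $\Phi''\le\bar\Phi''$ at $\tau_0$. Direct differentiation gives
$$\bar\Phi'+\frac{2-4\eta}\tau\bar\Phi=\frac{\tau^{-\eta}}\eta G_\nu+\tau^{2\eta-1}w'+(1-2\eta)\tau^{2\eta-2}w. \tag{4.6}$$

**Monotonicity.** When (4.6) is differentiated, the terms containing $w'$ cancel. By (2.2), $(\tau^{2\eta}E)'=\eta\tau^{2\eta-1}(2K-\tau^{-\alpha}G)$. Hence, at $\tau_0$,
$$\mathcal L'\ge\eta\tau^{2\eta-1}\Big[2K-\tau^{-\alpha}(G-G_\nu)-w''+(1-2\eta)(2-2\eta)\frac w{\tau^2}\Big]\ge-O(\epsilon),$$
by Lemma 4.4.

**Coercivity.** Taking the identity map as a competitor in $\mathcal M_h$ gives $G-G_\nu\ge w/h-O(\epsilon)$. So by (4.6), at $\tau_0$,
$$\begin{aligned}\tau^{-2\eta}\mathcal L&=K+\tau^{-\alpha}(G-G_\nu)-\eta\frac{w'}\tau-\eta(1-2\eta)\frac w{\tau^2}\\&\ge K-2\eta\frac{\sqrt{Kw}}\tau+\eta(2-3\eta)\frac w{\tau^2}-O(\epsilon)\ \ge\ \frac{2-4\eta}{2-3\eta}K-O(\epsilon).\end{aligned}$$

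At $\tau_0=1$, the first line and the bound $w\le hG+O(\epsilon)$ give $\mathcal L(1)\le C(d,p)E(1)+O(\epsilon)$. Therefore
$$\tau_1^{2\eta}K(\tau_1)\le C(d,p)E(1)+O(\epsilon).$$
Letting $\epsilon\to0$ proves Proposition 4.1. ∎

### 4.5. Scattering

The condition $p>p_*$ is equivalent to $2\alpha/3<1-s$, and it implies $p>2/d$. Choose $\theta\in[2\alpha/3,1-s)$. If $d=1$, then $s<1/2$, and we also require $\theta>1/2$. By Proposition 4.1, $\|\nabla v(\tau)\|_2\lesssim\tau^{-\theta/2}$ for $\tau\le1$.

We claim that, for some $\varrho$,
$$\|v(\tau)\|_\varrho\lesssim\tau^{-\beta}\qquad\text{with}\quad\beta<\frac d4-\frac s2-\frac d{2\varrho}. \tag{4.7}$$
For $d\ge3$, take $\varrho=2d/(d-2)$ and $\beta=\theta/2$. For $d=2$, take $\varrho$ large and $\beta=\theta/2$.

For $d=1$, fix $x_0$ and a real $\chi\in C_c^\infty$ with $\|\chi\|_2=1$. Put
$$\mu(\sigma)=\ell^{-1/2}\|\chi((\cdot-x_0)/\ell)\,v(\sigma)\|_2 .$$
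Then $\big|\mu(\sigma)-|v(\sigma,x_0)|\big|\lesssim\ell^{1/2}\|\partial_xv\|_2$. By (2.3), $|\mu'|\lesssim\ell^{-3/2}\|\partial_xv\|_2$. Taking $\ell=\sqrt\tau$ gives
$$\big||v(\tau,x_0)|-|v(2\tau,x_0)|\big|\lesssim\tau^{1/4-\theta/2}.$$
Summing dyadically proves (4.7) with $\varrho=\infty$ and $\beta=\theta/2-1/4$.

Since $\|u(t)\|_\varrho=t^{-d/2+d/\varrho}\|v(1/t)\|_\varrho$, estimate (4.7) implies $|u|^p\in L^{m(\varrho)}([1,\infty);L^{\varrho/p})$. Each of $z=u$, $\nabla u$ and $(x+2it\nabla)u$ satisfies $|(i\partial_t+\Delta)z|\lesssim|u|^p|z|$. By Lemma 2.1(a), $e^{-it\Delta}u(t)$ converges in $\Sigma$. This proves Theorem 2. ∎

## 5. Proof of Theorem 3

Now $p<1$, $\alpha<1$ and $1<s<d/2$.

We first recall the argument of [TY]. For $0<\sigma<\tau\le\tau_1$, conservation of mass and (2.2) give
$$\|v(\tau)-v(\sigma)\|_2^2=2\operatorname{Re}\int_\sigma^\tau\langle\partial_\tau v(\sigma'),v(\tau)\rangle\,d\sigma'\lesssim\tau^{1-\alpha}\,\tau_1^\alpha E(\tau_1). \tag{5.1}$$
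The same estimate holds on the circle. So $v(0)$ exists in $L^2$ and depends continuously on $u(0)\in\Sigma$. Hence
$$\mathcal N:=\|\nabla v(0)\|_2=\tfrac12\|xu_+\|_2\in[0,\infty]$$
is lower semicontinuous, and each set $\{\mathcal N>M\}$ is open. By Baire's theorem it suffices to show that these sets are dense. We may parametrize solutions by $v(1)\in\Sigma$.

### Step 1: amplification on the circle

Give $\mathbb R/2\pi\mathbb Z$ the normalized measure. For large $\Lambda$, put $a(\tau)=\Lambda\tau^{-\alpha}$ and $\tau_1=\Lambda^{1/\alpha}$. Let $f$ be the $H^1$ solution of
$$i\partial_\tau f+\partial_x^2f=aF(f),\qquad f(\tau_1)=\sqrt2\sin x .$$
It is odd and has mass one. In this step $\rho,j,K,G$ refer to $f$. At time $\tau_1$ we have $K+aG\lesssim1$. We claim that
$$\|\partial_xf(0)\|_2\to\infty\qquad\text{as }\Lambda\to\infty. \tag{5.2}$$

Let $D=\int[g(\rho)-g(1)-g'(1)(\rho-1)]\ge0$ and $H=K/a+D$. As in (2.2), $H'=\alpha K/(a\tau)$. Thus $0\le H\lesssim1$ on $(0,\tau_1]$. Moreover, there is an interval $J=[\tau_0,2\tau_0]\subset[1,\tau_1]$ on which the mean of $K/a$ is $O(1/\log\Lambda)$.

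We use a periodic version of the interaction virial identity (compare [PV]). Let $m(x)=\int_0^x(\rho-1)\,dy$, with $dy$ Lebesgue measure. Since $f$ is odd, $\partial_\tau m=-j$. By (2.3),
$$\frac d{d\tau}\int jm=\int\big(4|\partial_xf|^2-\partial_x^2\rho+aP(\rho)\big)(\rho-1)-\int j^2\ \ge\ c\,aD-2K .$$
Here we used $j^2\le4\rho|\partial_xf|^2$ and $D\lesssim\int(P(\rho)-P(1))(\rho-1)$.

Also $|\int jm|\lesssim\sqrt K\lesssim\sqrt a$, and $\tau\sqrt a\ge\sqrt\Lambda$ on $J$. Integrating over $J$ shows that the mean of $H$ on $J$ is $O(1/\log\Lambda)$. Since $H$ is increasing, Fatou's lemma gives $D(0)\to0$ as $\Lambda\to\infty$.

If (5.2) failed, a subsequence of the functions $f(0)$ would converge uniformly to a continuous odd function of modulus one. This is impossible.

### Step 2: amplification on $\mathbb R^d$

Let $\chi_L$ be a cutoff equal to one on $[-L,L]^d$, supported in $[-L-1,L+1]^d$, with derivatives bounded uniformly in $L$. Put $U_L=\Lambda^{1/p}\chi_L(x)f(\tau,x_1)$. On compact subintervals of $(0,\tau_1]$, this function is bounded and solves (2.1) with an error $O(L^{(d-1)/2})$ in $L^2$.

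Let $w_L$ be the exact solution with $w_L(\tau_1)=U_L(\tau_1)$. By (2.4), $\|w_L(\tau)-U_L(\tau)\|_2=o(L^{d/2})$ as $L\to\infty$, for each $\tau>0$. By (5.1), this also holds at $\tau=0$. Comparing difference quotients in $x_1$ gives
$$\liminf_{L\to\infty}(2L)^{-d/2}\|\nabla w_L(0)\|_2\ge\Lambda^{1/p}\|\partial_xf(0)\|_2 .$$
On the other hand, $w_L$ has energy $E(\tau_1)\lesssim\Lambda^{2/p}L^d$.

As $\tau\to\infty$, that is, as $t\to0$, the function $e^{-i\tau\Delta}w_L(\tau)$ converges in $\Sigma$ to a limit $\psi$. By (2.2), $\|\nabla\psi\|_2^2\le E(\tau_1)$. This $\psi$ is a conjugated and rescaled Fourier transform of the datum $u(0)$. By lower semicontinuity of $\mathcal N$, we may replace it by a nearby test function.

Together with (5.2), this proves the following. For every $A>0$ there are $\psi\in C_c^\infty$ and a solution $w$ of (2.1) with
$$\lim_{\tau\to\infty}\|w(\tau)-e^{i\tau\Delta}\psi\|_2=0,\qquad\|\nabla w(0)\|_2>A\|\nabla\psi\|_2. \tag{5.3}$$
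Fix a test vector field $\Theta$ with $\|\Theta\|_2=1$ and $|\langle w(0),\operatorname{div}\Theta\rangle|>A\|\nabla\psi\|_2$.

### Step 3: many small copies

Fix a solution $v_*$ with data in $\Sigma$, and fix $\epsilon,A>0$. Take $\psi$ and $w$ as in (5.3). For $\lambda\to0$, let
$$n=\big\lfloor\epsilon^2\lambda^{2-2s}/\|\nabla\psi\|_2^2\big\rfloor\to\infty,\qquad\beta=\|\nabla\psi\|_2/\|\psi\|_2 .$$
Choose points $x_1,\dots,x_n$ in $\{\beta\le\lambda|x|\le2\beta\}$ with mutual distances $\gtrsim\lambda^{-1}n^{-1/d}$. These distances tend to infinity because $s<d/2$. Put
$$U(\tau)=e^{i\tau\Delta}\sum_{k=1}^n\lambda^{s-d/2}\psi\Big(\frac{\cdot-x_k}\lambda\Big).$$
The summands have disjoint supports at $\tau=0$. So for small $\lambda$ we have $\|U(1)\|_\Sigma\le C(d)\epsilon$ and $\|U\|_2\sim\lambda$.

Let $v$ solve (2.1) with $v(1)=v_*(1)+U(1)$. We will show that
$$\|\nabla v(0)\|_2\ge A\epsilon/2\qquad\text{for small }\lambda. \tag{5.4}$$
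Since $A$ and $\epsilon$ are arbitrary, this proves density. From now on, constants may depend on $v_*,\psi,\epsilon,\Theta$, but not on $\lambda$ or on the parameter $T\ge1$ below.

For $\tau\ge1$ we have $|e^{i\tau\Delta}\psi|\lesssim\tau^{-d/2}\langle x/\tau\rangle^{-d-1}$. Summing over the separated points gives
$$\|U(\tau)\|_\infty\lesssim\lambda^{2/p}(\tau^{-d/2}+n)\qquad(\lambda^2\le\tau\le1).$$
Note that $\lambda^2n^p\sim\lambda^{2+2p-2\alpha}=o(\lambda^p)$. Therefore
$$\int_{T\lambda^2}^1\tau^{-\alpha}\|U\|_\infty^p\,d\tau\lesssim T^{-1}+o(1). \tag{5.5}$$

**The copies evolve linearly down to $\tau=T\lambda^2$.** On a fixed interval $[\tau_0,1]$,
$$\|F(v_*+U)-F(v_*)\|_2\lesssim\|U\|_{2/(1-p)}\le\|U\|_\infty^p\|U\|_2^{1-p}=o(\lambda).$$
Lemma 2.1(a) with $\varrho=2$ gives $\|(v-v_*-U)(\tau_0)\|_2=o(\lambda)$.

Let $\chi=\chi_0(\lambda x)$, where $\chi_0$ vanishes near $0$ and equals one for $|x|\ge\beta/2$. Since $xv_*(\tau_0)\in L^2$, we get $\|\chi(v-U)(\tau_0)\|_2=o(\lambda)$.

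Apply the cutoff version of (2.4) on $[T\lambda^2,\tau_0]$, with $e=-\tau^{-\alpha}F(U)$. By (2.2), $\|\nabla(v-U)\|_2\lesssim\tau^{-\alpha/2}$, so the cutoff term contributes $O(\lambda\tau_0^{1-\alpha/2})$. Using (5.5) and then letting $\tau_0\to0$, we obtain
$$\limsup_{\lambda\to0}\lambda^{-1}\|\chi(v-U)(T\lambda^2)\|_2\lesssim T^{-1}. \tag{5.6}$$

**At least half of the copies follow $w$ down to $\tau=0$.** The balls $B_k=B(x_k,3)$ are disjoint, and $n^{-1/2}\sim\lambda^{s-1}$. By (5.6) and the Minkowski and Chebyshev inequalities, at least $n/2$ indices $k$ satisfy both
$$\|(v-U)(T\lambda^2)\|_{L^2(B_k)}\lesssim\frac{\lambda^s}T,\qquad\int_0^{T\lambda^2}\|v\|_{H^1(B_k)}\,d\tau\lesssim\frac{(T\lambda^2)^{1-\alpha/2}}{\sqrt n}=o(\lambda^s). \tag{5.7}$$
For such $k$, let $\tilde v(\tau,x)=\lambda^{d/2-s}v(\lambda^2\tau,x_k+\lambda x)$. This function solves (2.1). All estimates below are uniform in $k$.

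At time $T\lambda^2$, the other copies in $U$ are negligible on $B_k$, because $e^{iT\Delta}\psi$ is a Schwartz function. By (5.3) and (5.7),
$$\|\tilde v(T)-w(T)\|_{L^2(|x|<3/\lambda)}\le\delta_T+o(1),\qquad\text{where }\delta_T\to0\text{ as }T\to\infty .$$
For any $\zeta\in C_c^\infty(B(0,3))$, the second bound in (5.7) shows that $[\Delta,\zeta(\lambda\cdot)]\tilde v\to0$ in $L^1([0,T];L^2)$. The same holds for $w$.

First take $\zeta=1$ on $B(0,2)$. The mass identity for $\zeta(\lambda\cdot)\tilde v$ shows that, for small $\lambda$,
$$\sup_{0\le\tau\le T}\|\tilde v(\tau)\|_{L^2(|x|<2/\lambda)}\lesssim1. \tag{5.8}$$

Next take $\zeta$ supported in $B(0,2)$ and equal to one on $B(0,1)$. For $\tau_2\in(0,1)$, apply Lemma 2.1(a) with $\varrho=2$ to $\zeta(\lambda\cdot)(\tilde v-w)$ on $[\tau_2,T]$. The constant does not depend on $T$, by (5.8) and because $\tau^{-\alpha}\in L^{2/\alpha}([\tau_2,\infty))$. Thus
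$$\|\tilde v(\tau_2)-w(\tau_2)\|_{L^2(|x|<1/\lambda)}\le C(\tau_2)\,\delta_T+o(1).$$

Finally, $p+1\le2$. So (5.8) and the equation give $|\frac d{d\tau}\langle\tilde v-w,\operatorname{div}\Theta\rangle|\lesssim\tau^{-\alpha}$ for $\tau\le\tau_2$. Altogether,
$$|\langle\tilde v(0)-w(0),\operatorname{div}\Theta\rangle|\lesssim\tau_2^{1-\alpha}+C(\tau_2)\,\delta_T+o(1).$$

Choose $\tau_2$ small, then $T$ large, and then $\lambda$ small. We get $|\langle\tilde v(0),\operatorname{div}\Theta\rangle|>A\|\nabla\psi\|_2$. Undoing the scaling,
$$\|\nabla v(0)\|_{L^2(B_k)}\ge\lambda^{s-1}A\|\nabla\psi\|_2$$
for at least $n/2$ indices $k$. Summing the squares gives (5.4). This proves Theorem 3. ∎
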